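\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PM}{\mathrm{PM}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Failure of reduced spectral synthesis]
{Failure of reduced spectral synthesis in non-discrete and in discrete groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-discrete locally compact group has a compact subset that
fails reduced spectral synthesis, and that one can be found inside any compact
set of positive Haar measure. This removes the hypothesis of an open abelian
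subgroup from a theorem of Shulman, Todorov and Turowska, and characterises
discreteness through reduced local spectral synthesis. We also construct a
finitely generated discrete group with a subset that fails reduced spectral
synthesis. Its Fourier algebra fails Ditkin's condition at infinity and has no
approximate identity. Consequently, locality cannot be dropped from the
transference theorems for operator synthesis and compact operator synthesis.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of P. Malliavin \cite{mall}, every non-discrete locally compact
abelian group contains a set that fails \emph{spectral synthesis}. E. Kaniuth and
A. T. Lau \cite{kl} extended this to all non-discrete locally compact groups $G$
by passing to an abelian subgroup, supplied in the profinite case by a theorem
of E. Zelmanov \cite{zel}. They showed that all closed subsets of $G$ satisfy
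spectral synthesis exactly when $G$ is discrete and its Fourier algebra $A(G)$
satisfies \emph{Ditkin's condition at infinity}, that is,
$u\in\overline{uA(G)}$ for all $u\in A(G)$. Whether the latter condition can
fail, and whether $A(G)$ can lack an (unbounded) approximate identity, have been
open questions; see \cite[Section 5]{aek} and \cite{lt}.

V. S. Shulman, I. G. Todorov and L. Turowska \cite{stt} introduced
\emph{reduced spectral synthesis}, in which only operators from the reduced
group C*-algebra are required to be synthesised. They found sets that fail it in
non-discrete groups with an open abelian subgroup, and in simply connected
nilpotent Lie groups \cite[Theorems 3.13 and 3.15]{stt}; the first of these
results is the form recently used in \cite{bfk}. Groups such as ${\rm SU}(2)$,
${\rm SL}_2(\bb R)$ and ${\rm SL}_2(\bb Q_p)$ are not covered. Passing to an
abelian subgroup does not help here, because a closed subgroup that is not open
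supports no non-zero element of the reduced C*-algebra
\cite[Remark 3.11]{stt}.

In this paper we remove all structural hypotheses:
\emph{in every non-discrete locally compact group, each compact set of positive
measure contains a compact null set that fails reduced spectral synthesis}
(Theorem \ref{th_main}). The proof does not use Zelmanov's theorem. This settles
the local form of the problem, since reduced local spectral synthesis is
automatic in discrete groups. We then show that its global form is not:
\emph{there is a finitely generated discrete group $G$ with a subset that fails
reduced spectral synthesis} (Theorem \ref{th_discrete}). For this group $A(G)$
fails Ditkin's condition at infinity, which answers the two questions above.

The paper is arranged as follows. Section \ref{s_p} fixes notation. Section
\ref{s_nd} treats non-discrete groups. As in Malliavin's work, the operator we
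produce has the form $\delta'(f)$ for a real function $f$. For Lie groups and
pro-$p$ groups, $f$ is a Gaussian series, an idea due in the abelian case to
J.-P. Kahane (see \cite{kah}); we build it from characters of pieces of the group
that are abelian at a given scale. For the remaining profinite groups we use a
Riesz-type product along subgroups.

Section \ref{s_d} contains the discrete example. It starts from a sequence of
probability measures that escapes to infinity in summably small steps. This is
the kind of obstruction to the approximation property found by V. Lafforgue and
M. de la Salle \cite{ls}. We obtain it from angle estimates in the manner of
\cite{dj,ej}, and from averages over growing parts of root subgroups, as used by
I. Oppenheim \cite{opp}. The main new step converts the cancellation between
consecutive measures into disjointness of supports. Section \ref{s_c} draws the
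consequences for operator synthesis.

The letters $c$ and $C$ denote positive constants that may change from line to
line, $\chi_F$ is the characteristic function of $F$, and $\Ex$ is expectation.
Results of \cite{stt} are numbered as in its arXiv version.

\section{Preliminaries}\label{s_p}

Let $G$ be a locally compact group with left Haar measure $m$, modular function
$\Delta$ and left regular representation $\lambda$. We regard integrable
functions as measures. The reduced C*-algebra $C_r^*(G)$ is the norm closure of
$\lambda(L^1(G))$, and $A(G)$ consists of the functions
$x\mapsto(\lambda_x\xi,\eta)$, $\xi,\eta\in L^2(G)$. Its dual is the von Neumann
algebra generated by $\lambda(G)$, with
$\langle\lambda(\mu),u\rangle=\int u\,d\mu$ for a measure $\mu$.

For a closed set $E$, let $I(E)$ be the ideal of functions in $A(G)$ that vanish
on $E$, and $J(E)$ the closure of the set of those with compact support disjoint
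from $E$. An operator is \emph{supported by} $E$ if it annihilates $J(E)$.
Following \cite{stt}, $E$ satisfies \emph{reduced spectral synthesis} if every
$T\in C_r^*(G)$ supported by $E$ annihilates $I(E)$. It satisfies
\emph{reduced local spectral synthesis} if every such $T$ annihilates
$I(E)\cap C_c(G)$. For compact $E$ the two notions coincide, as one sees by
multiplying by a function in $A(G)\cap C_c(G)$ equal to $1$ near $E$.

We use the following standard facts \cite{eym}. Translations and complex
conjugation are isometries of $A(G)$. The space $C_r^*(G)$ is invariant under
translations and is an $A(G)$-module. Extension by zero from an open subgroup
preserves the norms of both spaces. If $K$ is a compact normal subgroup, then
composition with the quotient map is an isometry of $A(G/K)$ into $A(G)$.
Moreover, a subset of an open subgroup $H$ that fails reduced spectral synthesis
in $H$ also fails it in $G$ \cite[Proposition 3.10]{stt}.

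Fix a real even Schwartz function $\varphi$ on $\bb R$ whose Fourier transform
$\hat\varphi(t)=\int\varphi(s)e^{-its}ds$ equals $1$ on $[-1,1]$ and vanishes off
$[-2,2]$. Set
$$\varphi_\eps(s)=\eps^{-1}\varphi(s/\eps),\qquad
\vartheta_\eps(s)=-s\varphi_\eps'(s)=\eps^{-1}\vartheta_1(s/\eps).$$
The function $\hat\vartheta_1=(t\hat\varphi)'$ also equals $1$ on $[-1,1]$ and
vanishes off $[-2,2]$. As $\eps\to0$, $\varphi'_\eps\to0$ uniformly off each
neighbourhood of $0$. Hence, if $f$ is real and continuous and $\sigma$ is a
measure on a compact set $F$, any norm limit of the operators
$\lambda(\varphi_\eps'(f)\sigma)$ as $\eps\to0$ is supported by
$\{x\in F:f(x)=0\}$.

We also use Hoeffding's inequality: the average of $N$ independent variables
with values in $[-1,1]$ differs from its mean by more than $\tau$ with
probability at most $2e^{-N\tau^2/2}$.

\section{Failure of reduced spectral synthesis in non-discrete groups}
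\label{s_nd}

Throughout this section, $F\subseteq G$ is compact and $m(F)>0$. We call $F$
\emph{non-synthetic at a null set} if it contains a compact Haar null set that
fails reduced spectral synthesis. Constants may depend on $G$ and $F$.

\subsection{A Gaussian criterion}

\begin{lemma}\label{l_mom}
Let $q\geq2$ be an integer, $V$ a symmetric open neighbourhood of $e$ with
$m(V^2)\leq\delta\leq1$, and $\rho:F\to[0,1]$ a Borel function. Let $h$ be a
bounded, jointly measurable, real random function that vanishes off $F$. Suppose
that, for $z_1,\dots,z_{2q}\in F$,
\begin{itemize}
\item[(a)] $|\Ex\prod_i h(z_i)|\leq D^{2q}\prod_i\rho(z_i)$;
\item[(b)] $|\Ex\prod_i h(z_i)|\leq\kappa^{2q}$ if, for some $i$, we have
$z_i^{-1}z_j\notin V$ for all $j\neq i$.
\end{itemize}
Set $\theta=\delta^{1/2}(\delta+\int_F\rho^2dm)^{1/2}$. Then
$\Ex\|\lambda(h)\|\leq C(\kappa+qD\delta^{-1/q}\theta)$,
where $C$ depends only on $G$ and $F$.
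\end{lemma}

\begin{proof}
Fix a compact neighbourhood $L_0$ of $e$ and let $L=L_0\cup FL_0$. Let $P$ be
multiplication by $\chi_L$, and $A=P\lambda(h)P$. Since
$(\lambda_x\chi_{L_0},\chi_L)=m(L_0)$ for $x\in F$,
$$m(L_0)(\lambda(h)\xi,\eta)=\int h(x)
\big((\lambda_x\otimes\lambda_x)(\chi_{L_0}\otimes\xi),\chi_L\otimes\eta\big)dx.$$
The unitary $\zeta(s,t)\mapsto\zeta(s,st)$ intertwines
$\lambda_x\otimes\lambda_x$ with $\lambda_x\otimes1$ and commutes with
$P\otimes1$. Hence $\|\lambda(h)\|\leq C\|A\|$.

The operator $A$ has kernel $h(xy^{-1})\Delta(y)^{-1}$ on $L\times L$. Write
$\tr(A^*A)^q$ as an integral over $x_1,y_1,\dots,x_q,y_q\in L$, and put
$z_{2j-1}=x_jy_j^{-1}$ and $z_{2j}=x_jy_{j+1}^{-1}$, where $y_{q+1}=y_1$. We take
$y_1,z_1,\dots,z_{2q-1}$ as new variables; then $z_{2q}$ is a function of
$z_1,\dots,z_{2q-1}$. Each substitution contributes values of $\Delta^{\pm1}$ on
$F\cup L$, and so
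$$\Ex\|A\|^{2q}\leq\Ex\tr(A^*A)^q\leq C^{2q}\int_{F^{2q-1}}
\Big|\Ex\prod_{i=1}^{2q}h(z_i)\Big|\,dz_1\cdots dz_{2q-1}.$$
Join $i,j\leq2q-1$ by an edge if $z_i^{-1}z_j\in V^2$. If two vertices are
isolated, then $z_{2q}$ lies in $z_iV$ for at most one of them, and (b) applies.
Otherwise the graph contains a spanning forest with at most one isolated vertex.
There are at most $(2q)^{2q}$ such forests.

Consider a tree with $k\geq2$ vertices, and integrate $\prod\rho(z_i)$ subject to
its edge relations. Removing leaves until one edge remains, and then applying
the Cauchy--Schwarz inequality, gives the bound
$\delta^{k-1}\int_F\rho^2\leq\theta^k$. An isolated vertex contributes at most
$m(F)$. As $\delta\leq\theta\leq C$, it follows from (a) that
$\Ex\|A\|^{2q}\leq C^{2q}(\kappa^{2q}+(2qD\theta)^{2q}\delta^{-2})$.
\end{proof}

We write $u=f+o(f)$ \emph{on} $F$ if for each $\eta>0$ there is $\tau>0$ such
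that $|u(x)-f(x)|\leq\eta|f(x)|$ whenever $x\in F$ and $|f(x)|\leq\tau$.

\begin{proposition}\label{p_gauss}
Let $b>1$ and $a_n=n^5b^{-n}$. Let $X_n$, $n\geq n_0$, be independent random
functions, each a finite combination of real functions in $A(G)$ with
independent standard Gaussian coefficients. Suppose that there are symmetric
open neighbourhoods $V_n$ of $e$ such that, for $x,y\in F$,
\begin{itemize}
\item[(i)] $m(V_n^2)\leq Cb^{-3n}$;
\item[(ii)] $c\leq\Ex X_n(x)^2\leq C$;
\item[(iii)] $|\Ex X_n(x)X_n(y)|\leq Cn^{-2}$ if $x^{-1}y\notin V_n$.
\end{itemize}
Suppose also that, almost surely, $f=\sum a_nX_n$ converges uniformly and there
exists $u\in A(G)$ with $u=f+o(f)$ on $F$. Then $F$ is non-synthetic at a null
set.
\end{proposition}

\begin{proof}
Let $\psi$ be a real Schwartz function with $\hat\psi$ supported in
$\{1\leq|t|\leq4\}$. We claim that, for small $\eps$,
\begin{equation}\label{eq_key}
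\Ex\|\lambda(\psi(f/\eps)\chi_F)\|\leq C_\psi\,\eps^2(\log\eps)^{-2}.
\end{equation}
Put $\eps_n=a_n/n^2$ and choose $n$ with $\eps_{n+1}<\eps\leq\eps_n$. We
condition on $Y=f-a_nX_n$ and apply Lemma \ref{l_mom} with
$$h=\psi(f/\eps)\chi_F,\quad q=n,\quad V=V_n,\quad\delta=Cb^{-3n},\quad
\rho=(1+|Y|/a_n)^{-1}.$$
Since $|h|\leq C(1+|f|/a_n)^{-1}\leq C\rho(1+|X_n|)$, H\"older's inequality gives
(a) with $D=C\sqrt n$.

To check (b), suppose that $z_1^{-1}z_j\notin V_n$ for $j>1$. Let
$Z=\sum_{i\leq2n}t_iX_n(z_i)$, where $1\leq|t_i|\leq4$. By (ii) and (iii),
$|\Ex ZX_n(z_1)|\geq c-C/n$. Thus $\Ex Z^2$ is bounded below for large $n$, and
$|\Ex e^{ia_nZ/\eps}|\leq e^{-cn^4}$. Applying Fourier inversion to each factor
$h(z_i)$, we obtain (b) with $\kappa=Ce^{-cn^3}$.

The Gaussian variables $Y(x)$, $x\in F$, have variances bounded below, uniformly
in $n>n_0$. Hence $\Ex\int_F\rho^2\leq Ca_n$, and
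$\Ex\theta\leq Cn^{5/2}b^{-2n}$. As $\delta^{-1/n}$ is bounded, the left hand
side of (\ref{eq_key}) is at most $Cn^4b^{-2n}=C\eps_n^2n^{-2}$. This proves the
claim.

From now on $\eps$ runs through the numbers $2^{-k}$. We have
$$\varphi'_{\eps/2}-\varphi'_\eps=\eps^{-2}\psi_1(\cdot/\eps),\qquad
\vartheta_{\eps/2}-\vartheta_\eps=\eps^{-1}\psi_2(\cdot/\eps),$$
with fixed functions $\psi_1,\psi_2$ of the above kind. By (\ref{eq_key}),
$\lambda(\varphi_\eps'(f)\chi_F)$ converges in norm, almost surely, to some
$T\in C_r^*(G)$. It is supported by $E=\{x\in F:f(x)=0\}$, and $m(E)=0$ almost
surely by Fubini's theorem.

Pairing with a function in $A(G)$ equal to $1$ on $F$, we also see from
(\ref{eq_key}) that $\int_F\vartheta_\eps(f)dm$ converges, almost surely and in
mean, to a random variable $\ell$. Thus
$$\Ex\ell=\int_F\big(2\pi\Ex f(x)^2\big)^{-1/2}dx>0,$$
and $\ell\neq0$ with positive probability. The expectations of
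$\int_F|\vartheta_\eps(f)|dm$ are bounded, so by Fatou's lemma
$M=\liminf\int_F|\vartheta_\eps(f)|dm$ is almost surely finite.

Fix an outcome with all these properties. The function $u$ vanishes on $E$, and
$$\langle T,u\rangle+\ell=\lim_{\eps\to0}\int_F(u-f)\varphi_\eps'(f)\,dm.$$
Splitting the integral at $|f|=\tau$ bounds the limit in modulus by $\eta M$, for
every $\eta>0$. Hence $\langle T,u\rangle=-\ell\neq0$.
\end{proof}

In both applications, $X_n$ is built in the same way. Take a relatively compact
open set $U$, unimodular Borel functions $\gamma_j$ on $U$ for
$1\leq j\leq n^6$, and a finite set $\cl C\subseteq G$ such that each point lies
in at most $C$ of the sets $gU$, $g\in\cl C$. Put
$\eta_j=m(U)^{-1/2}\gamma_j\chi_U$ and $\phi_j(x)=(\lambda_x\eta_j,\eta_j)$. Let
$\zeta_{g,j}$ be independent complex variables whose real and imaginary parts are
independent standard Gaussians. For $S\subseteq\cl C$, set
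$$X_{n,S}(x)=n^{-3}\sum_j\sum_{g\in S}\re\big(\zeta_{g,j}\phi_j(g^{-1}x)\big),
\qquad X_n=X_{n,\cl C}.$$
Then
\begin{equation}\label{eq_cov}
\Ex X_n(x)X_n(y)=\sum_{g\in\cl C}n^{-6}\sum_j
\re\big(\phi_j(g^{-1}x)\overline{\phi_j(g^{-1}y)}\big).
\end{equation}
We have $\sum_{g\in S}\zeta_{g,j}\phi_j(g^{-1}x)
=(\lambda_x\eta_j,\sum_{g\in S}\bar\zeta_{g,j}\lambda_g\eta_j)$, and the
supports of the vectors $\lambda_g\eta_j$ have bounded overlap. Therefore
\begin{equation}\label{eq_anorm}
\Ex\|X_{n,S}\|_{A(G)}\leq Cn^3|S|^{1/2}.
\end{equation}

\subsection{Lie groups}

\begin{proposition}\label{p_lie}
Suppose that $G$ has a compact normal subgroup $K$ such that $G/K$ is a Lie group
of dimension $d\geq1$. Then $F$ is non-synthetic at a null set.
\end{proposition}

\begin{proof}
The hypotheses of Proposition \ref{p_gauss} lift from $G/K$ and the image of $F$
to $G$ and $F$. So it suffices to verify them when $G$ is a Lie group. Fix a
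Euclidean structure on its Lie algebra, and let $B(r)=\{\exp Y:|Y|<r\}$. For
small $r$, $m(B(r))$ is comparable to $r^d$, and
$\log(xy)=\log x+\log y+O(r^2)$ for $x,y\in B(r)$. For large $n$, set
$$b=2^{d/3},\quad r=2^{-n},\quad s=r^{3/5},\quad V_n=B(r),\quad U=B(s).$$
Then (i) holds. Let $\cl C\subseteq F$ be maximal subject to
$g^{-1}g'\notin B(s/2)$ for $g\neq g'$. The sets $gB(s/2)$ cover $F$, and the
sets $gB(s/5)$ are disjoint. Hence $|\cl C|\leq Cs^{-d}=Cb^{9n/5}$, and the sets
$gB(3s)$ have bounded overlap.

There are vectors $\xi_j$, $1\leq j\leq n^6$, with $|\xi_j|\leq n^2/r$ and
\begin{equation}\label{eq_bias}
\Big|n^{-6}\sum_j\cos(\xi_j\cdot Y)\Big|\leq3n^{-2},\qquad r\leq|Y|\leq1.
\end{equation}
Indeed, take independent centred Gaussian vectors with covariance $(n/r)^2I$. The
bound on $|\xi_j|$ holds with probability tending to $1$, and
$0\leq\Ex\cos(\xi_j\cdot Y)\leq e^{-n^2/2}$ for $|Y|\geq r$. Now apply
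Hoeffding's inequality with $\tau=n^{-2}$ at the $e^{O(n)}$ points of a net of
mesh $rn^{-4}$ in the shell $r\leq|Y|\leq1$.

Let $\gamma_j(y)=e^{i\xi_j\cdot\log y}$ and $\omega(x)=m(xU\cap U)/m(U)$. The
functions $\phi_j$ vanish off $B(3s)$, and on this set
$$\phi_j(x)=\omega(x)e^{-i\xi_j\cdot\log x}+O(n^2s^2/r).$$
Note that $s^2/r=r^{1/5}$. By (\ref{eq_cov}), the covariance of $X_n(x)$ and
$X_n(y)$ vanishes unless $x^{-1}y\in B(7s)$, in which case it equals
$$\Big(\sum_{g\in\cl C}\omega(g^{-1}x)\omega(g^{-1}y)\Big)\,
n^{-6}\sum_j\cos\big(\xi_j\cdot\log(x^{-1}y)\big)+O(n^2r^{1/5}).$$
The first sum is bounded, and $\omega\geq m(B(s/4))/m(U)\geq c$ on $B(s/2)$. This
gives (ii), and (\ref{eq_bias}) gives (iii). Finally, (\ref{eq_anorm}) yields
$\Ex\|a_nX_n\|_{A(G)}\leq Cn^8b^{-n/10}$. Thus $f\in A(G)$ almost surely, and we
may take $u=f$.
\end{proof}

\subsection{Profinite groups}

The next lemma iterates the classical counting argument that produces large
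abelian normal subgroups of finite $p$-groups.

\begin{lemma}\label{l_chain}
An infinite, topologically finitely generated pro-$p$ group has a decreasing
sequence of open normal subgroups $N_n$ of index $p^n$ such that $N_{n'}/N_n$ is
abelian, where $n'=n-\lfloor\sqrt n/2\rfloor$.
\end{lemma}

\begin{proof}
Let $w(i)=\max\{1,\lfloor\sqrt i\rfloor\}$. Since $n'+w(n')\geq n$, it suffices
to make every $N_i/N_{i+w(i)}$ abelian.

First let $Q$ be a group of order $p^k$, and put $N_i=\{e\}$ for $i\geq k$.
Suppose that $0\leq i<k$ and that $N_{i+1},N_{i+2},\dots$ have been chosen. The
group $M=N_{i+1}/N_{i+w(i)}$ is abelian, of order at most $p^{w(i)-1}$. It
therefore has at most $p^{(w(i)-1)^2}\leq p^i$ automorphisms. The centraliser of
$M$ in $Q$ is thus a normal subgroup of index at most $p^i$ that contains
$N_{i+1}$. Its image in $Q/N_{i+1}$ is non-trivial, and so contains a central
subgroup $N_i/N_{i+1}$ of order $p$. The group $N_i/N_{i+w(i)}$ is abelian,
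since $M$ is central in it and the quotient by $M$ is cyclic.

The given group has arbitrarily large finite quotients, and only finitely many
open subgroups of each index. A diagonal argument completes the proof.
\end{proof}

\begin{proposition}\label{p_prop}
Suppose that $G$ is compact and has an infinite, topologically finitely generated
pro-$p$ quotient. Then $F$ is non-synthetic at a null set.
\end{proposition}

\begin{proof}
Pull the subgroups of Lemma \ref{l_chain} back to $G$. Let $b=p^{1/3}$,
$V_n=N_n$ and $U=N_{n'}$, and let $\cl C$ be a transversal for $G/U$. By
Hoeffding's inequality, for large $n$ there are characters $\gamma_j$ of $U/N_n$,
$1\leq j\leq n^6$, with $|n^{-6}\sum_j\re\gamma_j(z)|\leq n^{-2}$ for all
$z\in U\setminus N_n$. Here $\phi_j=\bar\gamma_j\chi_U$, so (\ref{eq_cov}) gives
conditions (i)--(iii).

By the Borel--Cantelli lemma, almost surely $\max|\zeta_{g,j}|\leq n$, and hence
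$\|X_n\|_\infty\leq n^4$, for all large $n$. The series for $f$ thus converges
uniformly. Its partial sum $f_k=\sum_{i\leq k}a_iX_i$ is constant on the cosets
of $N_k$. With $\tau_n=n^{10}b^{-n'}$, almost surely
$\|f-f_{n'}\|_\infty\leq\tau_n/2$ for all large $n$.

We keep $X_n$ only near the zeros of $f$. Let
$S_n=\{g\in\cl C:|f_{n'}(g)|\leq\tau_n\}$. For large $n$ this set is independent
of $X_n$, and $\Ex|S_n|\leq Cp^{n'}\tau_n=Cn^{10}b^{2n'}$. By (\ref{eq_anorm}),
$$\Ex\|a_nX_{n,S_n}\|_{A(G)}\leq Cn^{13}b^{n'-n},$$
which is summable. Choose a (random) $n_1$ beyond which the above almost sure
bounds hold, and set
$$u=f_{n_1}+\sum_{n>n_1}a_nX_{n,S_n}\in A(G).$$
If $n>n_1$ and $X_{n,S_n}(x)\neq X_n(x)$, then $X_{n,S_n}(x)=0$ and
$|f(x)|\geq\tau_n/2$. In this case
$a_n|X_n(x)|\leq n^9b^{-n}\leq2b^{n'-n}|f(x)|$. Therefore
$$|u(x)-f(x)|\leq2|f(x)|\sum_{n:\ \tau_n\leq2|f(x)|}b^{n'-n}.$$
The last sum tends to zero with $f(x)$, so Proposition \ref{p_gauss} applies.
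\end{proof}

Recall that the Frattini subgroup $\Phi(G)$ of a profinite group is the
intersection of its maximal open subgroups.

\begin{proposition}\label{p_fr}
Suppose that $G$ is profinite and $\Phi(G)$ is not open. Then $F$ is
non-synthetic at a null set.
\end{proposition}

\begin{proof}
Let $m(G)=1$. An open normal subgroup $N$ is not contained in $\Phi(G)$, so there
is a proper open subgroup $H$ with $HN=G$. Let $D=[G:H]\chi_{xH}$ for some $x$,
and let $P$ be the central projection given by averaging over $N$. If $h$ is
constant on the cosets of $N$, then
\begin{equation}\label{eq_sup}
\lambda(hD)P=\lambda(h),\qquad\|\lambda(hD)\|=\|\lambda(h)\|.
\end{equation}
The first identity holds because $xH$ meets all cosets of $N$ in sets of equal
measure. For the second, translate so that $x=e$. The restriction of $\lambda$
to $H$ is a multiple of the regular representation of $H$, and
$H/(H\cap N)\cong G/N$. So both norms equal the norm of convolution by $h$ on
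$G/N$, with respect to normalised Haar measure.

Put $\eta_k=1/(2\sqrt k)$, $N_0=G$ and $g_0=1$. Given $N_{k-1}$ and $g_{k-1}$,
choose a proper open subgroup $H_k$ with $H_kN_{k-1}=G$, and set
$$D_k=[G:H_k]\chi_{x_kH_k},\qquad g_k=g_{k-1}(1-\eta_k+\eta_kD_k).$$
By averaging over cosets, we can choose $x_k$ so that
$\int_Fg_k\geq\int_Fg_{k-1}$. Next choose an open normal subgroup
$N_k\subseteq N_{k-1}\cap H_k$ so small that $F_k=FN_k$ satisfies
$\int_{F_k\setminus F}g_k\leq2^{-k}$. Let $P_k$ be the projection associated with
$N_k$.

Let $\nu$ be a weak* cluster point of the probability measures $g_km$. Then
$\nu(F_k)=\int_{F_k}g_k$ and, $F$ being closed, $\nu(F)\geq\int_Fg_k\geq m(F)$.
Hence $\sigma=\chi_F\nu$ is non-zero and $\nu(F_k\setminus F)\leq2^{-k}$. Let
$$f=\sum_{k\geq1}k^{-2}\chi_{x_kH_k}\in A(G),$$
with partial sums $f_k$.

Fix $t\in\bb R$ and $l\geq1$, and let $h_k=\chi_{F_l}g_ke^{itf_k}$ for $k\geq l$.
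Then $\|\lambda(h_l)\|\leq1$ and $h_k=h_{k-1}(\alpha+\beta D_k)$, where
$$\alpha=1-\eta_k,\qquad
\beta=\eta_ke^{is}+(1-\eta_k)\frac{e^{is}-1}{[G:H_k]},\qquad s=\frac t{k^2}.$$
By (\ref{eq_sup}),
\begin{equation}\label{eq_step}
\lambda(h_k)=(\alpha+\beta)\lambda(h_{k-1})P_{k-1}
+\beta\lambda(h_{k-1}D_k)(P_k-P_{k-1}),
\end{equation}
and so $\|\lambda(h_k)\|\leq\max\{|\alpha+\beta|,|\beta|\}\|\lambda(h_{k-1})\|$.
Now $\alpha+\beta=1-\theta+\theta e^{is}$ with $\eta_k\leq\theta\leq3/4$. Hence
$$|\alpha+\beta|^2\leq1-\eta_k\sin^2(s/2),\qquad
|\beta|\leq\eta_k+(1-\eta_k)|\sin(s/2)|.$$
The maximum is thus always at most $1$, and is at most $1-c\eta_k$ when
$1\leq|s|\leq2$.

For $t=0$, the increments $\lambda(h_k)-\lambda(h_{k-1})$ have orthogonal central
supports and norms at most $\eta_k$, by (\ref{eq_step}). Thus
$\lambda(\chi_{F_l}\nu)\in C_r^*(G)$ for all $l$. It follows that
$\lambda(\sigma)$, and hence each $\lambda(e^{itf}\sigma)$, lies in $C_r^*(G)$.

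For large $|t|$, let $l$ be the largest integer less than $(|t|/2)^{1/2}$. Since
$\chi_{F_l}e^{itf}\nu$ is a weak* cluster point of $(h_k)$,
$$\|\lambda(e^{itf}\sigma)\|\leq2^{-l}+\prod_{l<k\leq|t|^{1/2}}(1-c\eta_k)
\leq Ce^{-c|t|^{1/4}}.$$
In particular, the image of $\sigma$ under $f$ has a continuous density
$w\not\equiv0$. Choose $y$ with $w(y)>0$ and $m(f^{-1}(y))=0$. As $\eps\to0$,
$$\lambda(\varphi_\eps'(f-y)\sigma)=\frac1{2\pi}\int_{\bb R}
it\,\hat\varphi(\eps t)e^{-ity}\lambda(e^{itf}\sigma)\,dt$$
converges in norm to some $T\in C_r^*(G)$ supported by $F\cap f^{-1}(y)$. Finally,
$$\langle T,f-y\rangle=-\lim_{\eps\to0}\int\vartheta_\eps(s-y)w(s)\,ds=-w(y)\neq0.
\qedhere$$
\end{proof}

\subsection{The general case}

\begin{theorem}\label{th_main}
Let $G$ be a non-discrete locally compact group and $F\subseteq G$ a compact set
of positive Haar measure. Then $F$ contains a compact set of Haar measure zero
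that fails reduced local spectral synthesis, and hence reduced spectral
synthesis.
\end{theorem}

\begin{proof}
We may replace $G$ by any open subgroup, since a translate of $F$ meets it in a
compact set of positive measure.

By the Gleason--Yamabe theorem \cite{tao}, for each neighbourhood $U$ of $e$
there are an open subgroup $G_1$ and a compact normal subgroup $K\subseteq U$ of
$G_1$ such that $G_1/K$ is a Lie group. If $G$ is not totally disconnected,
choose $U$ not containing the identity component. Then $G_1/K$ has positive
dimension, and Proposition \ref{p_lie} applies.

Otherwise, by van Dantzig's theorem, we may assume that $G$ is infinite and
profinite. By Proposition \ref{p_fr}, we may assume that $Q=\Phi(G)$ is open in
$G$, and also that $\Phi(Q)$ is open in $Q$. We use the following facts from
\cite[Chapter 2]{rz}. The group $\Phi(G)$ is pronilpotent, so $Q=\prod_pQ_p$ is
the product of its Sylow subgroups, and $\Phi(Q)=\prod_p\Phi(Q_p)$. A pro-$p$
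group is topologically finitely generated if its Frattini subgroup is open, and
is trivial if it equals its Frattini subgroup. Thus only finitely many $Q_p$ are
non-trivial, and all are finitely generated. One of them is infinite, and
Proposition \ref{p_prop} applies to $Q$.
\end{proof}

\section{Failure of reduced spectral synthesis in a discrete group}\label{s_d}

All groups in this section are discrete. For a finitely supported function $x$,
we write $\|x\|_\lambda=\|\lambda(x)\|$ and $\|x\|_1=\sum|x(g)|$. The product
$xy$ is pointwise, $x*y$ is convolution, and $m_H$ is the uniform probability
measure on a finite subgroup $H$. On a finite abelian group $W$, we put
$\|x\|_{\PM}=\|x\|_\lambda/|W|$. This is the largest modulus of a Fourier
coefficient of $x$, and it is multiplicative on tensor products.

\subsection{Separating supports}

The following lemma turns a small product into a zero product. It is a finite
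analogue of Malliavin's construction.

\begin{lemma}\label{l_sep}
Let $a$ be a large integer, $\sigma=2^{-6a}$, and $W=W'\times\bb Z_2^{800a^3}$
with $W'$ finite abelian. Let $t$ and $v$ be real functions on $W$ that depend
only on the coordinate in $W'$, with $v$ taking values in $\sigma^2\bb Z$. Then
there are functions $\tilde t,\tilde v$ on $W$ with $\tilde t\tilde v=0$ and
\begin{align*}
\|\tilde v-v\|_{A(W)}&\leq Ca\sigma^{1/6},\\
\|\tilde t-t\|_\lambda&\leq Ca^3\big(\sigma^{1/6}\|t\|_\lambda
+\sigma^{-1/3}\|tv\|_\lambda+\sigma^{-2/3}\|tv^2\|_1\big),
\end{align*}
where $C$ is absolute.
\end{lemma}

\begin{proof}
Put $J=10a$, $N=2^J$, $h=\sigma^2$ and $\delta=2^{-a}$. Thus $hN=\sigma^{1/3}$
and $\delta=\sigma^{1/6}$. All Fourier coefficients of
$\beta(x,y)=(-1)^{x\cdot y}$ on $\bb Z_2^a\times\bb Z_2^a$ have modulus $\delta$,
and its Fourier algebra norm is $1/\delta$. Take $4J^2$ copies $\beta_{r,i}$ of
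$\beta$ on disjoint sets of coordinates of $\bb Z_2^{800a^3}$, and let
$$X=\sum_{r=1}^{4J}\sum_{i=0}^{J-1}2^{i-1}\beta_{r,i},\qquad
D(\theta)=\prod_{i=0}^{J-1}\cos(2^{i-1}\theta)
=\frac{\sin(N\theta/2)}{N\sin(\theta/2)}.$$
The function $X$ is integer valued, and $\tilde v=v+hX$ satisfies the first
estimate.

Expanding each factor $e^{is\beta}=\cos s+i\beta\sin s$, we obtain
\begin{align*}
\|e^{i\theta X}-D(\theta)^{4J}\|_{\PM}&\leq(1+\delta)^{4J^2}-1\leq8J^2\delta,\\
\|e^{i\theta X}\|_{\PM}&\leq\min\{1,(|D(\theta)|+2J\delta)^{4J}\}.
\end{align*}
For $4\pi/N\leq|\theta|\leq\pi$ we have $|D(\theta)|\leq1/4$, so both
$\|e^{i\theta X}\|_{\PM}$ and $D(\theta)^{4J}$ are at most $N^{-4}$. Hence,
integrating over $[-\pi,\pi]$,
\begin{equation}\label{eq_int}
\int\|e^{i\theta X}-D^{4J}\|_{\PM}\,d\theta\leq\frac{CJ^2\delta}N,\qquad
\int|\theta|^k\|e^{i\theta X}\|_{\PM}\,d\theta\leq\frac C{N^{k+1}}
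\end{equation}
for $k=1,2$. Also, $D^{4J}\geq1/2$ when $|\theta|\leq1/(JN)$, and so
$\kappa=\int D^{4J}d\theta\geq1/(JN)$. Set
$$\tilde t=\frac{2\pi}\kappa\,t\,\chi_{\{\tilde v=0\}}
=\frac1\kappa\int t\,e^{i\theta v/h}e^{i\theta X}d\theta.$$
Then $\tilde t\tilde v=0$, and
$$\tilde t-t=\frac1\kappa\int\Big(t\,(e^{i\theta X}-D^{4J})
+t\,(e^{i\theta v/h}-1)\,e^{i\theta X}\Big)d\theta.$$
Both terms are tensor products, and Taylor's formula gives
$$\|t(e^{i\theta v/h}-1)\|_\lambda\leq|\theta|h^{-1}\|tv\|_\lambda
+\theta^2h^{-2}\|tv^2\|_1.$$
The second estimate now follows from (\ref{eq_int}).
\end{proof}

\subsection{The group}

Consider the $\bb F_2$-vector space with basis $(\mathbf e_k)_{k\geq0}$. Let $R$
be the algebra generated by the operators $s_i\mathbf e_k=\mathbf e_{2k+i}$,
$i=0,1$, and their transposes $s_i^*$. This is the Leavitt algebra, and
$$s_i^*s_j=\delta_{ij},\qquad s_0s_0^*+s_1s_1^*=1.$$
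For a binary word $\alpha$, let $s_\alpha$ be the corresponding product and
$s_\alpha^*$ its transpose. The elements $s_\alpha s_\beta^*$ with
$|\alpha|=|\beta|=n$ are matrix units, and span a unital subalgebra
$R_n\cong M_{2^n}(\bb F_2)$. Let $A_n$ be the span of those $s_\alpha s_\beta^*$
for which $(|\alpha|,|\beta|)$ is $(n,n)$, $(n+1,n)$ or $(n,n+1)$. It is an
$R_n$-bimodule of dimension at most $5\cdot4^n$, it contains $1,s_i,s_i^*$, and
\begin{equation}\label{eq_An}
A_n\subseteq A_{n+1}=\sum_{i,j}s_iA_ns_j^*.
\end{equation}

Let $e_{pq}(x)$, $0\leq p\neq q\leq4$, be the elementary matrices in
${\rm GL}_5(R)$. Denote by $K_{n,1},\dots,K_{n,5}$ the finite groups
$$e_{01}(A_n),\quad e_{12}(A_n),\quad e_{23}(A_n),\quad e_{31}(A_n),\quad
e_{34}(A_n),$$
and by $\Sigma_n$ their union. For the rest of the section, $G$ is the group
generated by $\Sigma_0$, and $|g|$ is the word length. Put
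$$z_k=e_{04}(s_0^k),\qquad W_j=\langle z_1,\dots,z_j\rangle,\qquad
Z=\bigcup_jW_j.$$

\begin{lemma}\label{l_group}
{\rm(i)} Each element of $\Sigma_{n+1}$ is a product of at most $C$ elements of
$\Sigma_n$.

{\rm(ii)} The $z_k$ are independent central involutions of $G$, and
$|z_k|\leq Ck^2$.

{\rm(iii)} The group $H=\langle K_{n,i},K_{n,k}\rangle$ meets $Z$ trivially. It
has order at most $2^{C4^n}$, and its elements have length at most $C^{n+1}$.
Moreover,
$$\|m_{K_{n,i}}*m_{K_{n,k}}-m_{K_{n,k}}*m_{K_{n,i}}\|_\lambda
\leq2\cdot2^{-2^{n-1}}.$$
\end{lemma}

\begin{proof}
Call a pair $(p,q)$ admissible if $p\neq q$, $p\neq4$ and $q\neq0$. We use the
identity $e_{pq}(xy)=[e_{pr}(x),e_{rq}(y)]$ for distinct $p,r,q$. Since
$1\in A_n$, it shows that $e_{pq}(A_n)$ consists of boundedly long products from
$\Sigma_n$ for all admissible $(p,q)$. For such a pair we can always take
$r\in\{1,2,3\}$, and then $(p,r)$ and $(r,q)$ are admissible. Now (\ref{eq_An})
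gives (i), and halving the exponent $k$ repeatedly gives $|z_k|\leq Ck^2$. The
powers of $s_0$ are linearly independent, and $e_{04}(R)$ commutes with all the
generators. This proves (ii).

In (iii), either the two groups commute, and the claims are clear, or they are
$e_{pr}(A_n)$ and $e_{rq}(A_n)$ for distinct $p,r,q$ with $(p,q)\neq(0,4)$. In the
second case, $H=e_{pr}(A_n)e_{rq}(A_n)e_{pq}(B)$, where $B$ is the span of
$A_nA_n$. This space lies in the span of the $s_\alpha s_\beta^*$ with
$|\alpha|,|\beta|\leq n+2$, so $\dim B\leq C4^n$. Together with (i), this gives
the first three claims.

Let $\pi$ be an irreducible representation of $H$. It acts on $e_{pq}(B)$ by a
character $\omega$ of $B$. Let $P$ and $P'$ be the averages of $\pi$ over
$e_{pr}(A_n)$ and $e_{rq}(A_n)$. If $\omega$ is trivial, they commute.
Otherwise,
$$A'=\{x\in A_n:\omega(xy)=1\text{ for all }y\in A_n\}$$
is a proper right $R_n$-submodule of $A_n$, and so has codimension at least
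$2^n$. If $x\notin A'$, then $\pi(e_{pr}(x))$ anticommutes with some
$\pi(e_{rq}(y))$, whence $P'\pi(e_{pr}(x))P'=0$. Averaging over $x$, we obtain
$\|PP'\|^2=\|P'PP'\|\leq2^{-2^n}$.
\end{proof}

An \emph{atom of level $n$} is a function
$$\delta_g*(m_{K_{n,i}}*m_{K_{n,k}}-m_{K_{n,k}}*m_{K_{n,i}})*\delta_{g'},$$
and its \emph{carrier} is the set $g\langle K_{n,i},K_{n,k}\rangle g'$. As $Z$ is
central, the carrier is a left coset of a finite subgroup that meets $Z$
trivially. The \emph{weight} of a linear combination of atoms is the sum of the
moduli of its coefficients.

Let $n(j)$ be the least integer with $2^{n(j)}\geq20\log_2j$. For $j\geq2$, atoms
of level at least $n(j)$ have norm at most $j^{-8}$, and $n(j+1)\leq n(j)+1$.
Since $G$ is infinite and finitely generated, there is a sequence $(g_k)$ with
$|g_k|=k$ and $g_k^{-1}g_{k+1}\in\Sigma_0$. Define probability measures
$$\nu_n=m_{K_{n,1}}*\cdots*m_{K_{n,5}},\qquad
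\mu_j=\delta_{g_{j^5}}*\nu_{n(j)}*m_{W_j}.$$

\begin{lemma}\label{l_flow}
For large $j$, we have
\begin{equation}\label{eq_flow}
\mu_j-\mu_{j+1}=\sum_{l\in\Lambda_j}w_l\,x_l*m_{W_j},
\end{equation}
where the $x_l$ are atoms of level $n(j)$ or $n(j+1)$, with carriers $Q_l$, and
$$\sum_l|w_l|\leq Cj^4,\qquad\sum_l|Q_l|\leq e^{C\log^2j}.$$
Each element $g$ of $\Omega_j=\bigcup_lQ_lW_j$ satisfies
$j^5-Cj^3\leq|g|\leq(j+1)^5+Cj^3$.
\end{lemma}

\begin{proof}
Let $g\in K_{n,i}$. Let $\nu'$ be obtained from $\nu_n$ by moving the factor
$m_{K_{n,i}}$ to the right end. This takes at most four transpositions, so
$\nu_n-\nu'$ is a combination of atoms of weight at most $4$. As
$\nu'*\delta_g=\nu'$, the function
$\nu_n*(\delta_g-\delta_e)=(\nu_n-\nu')*(\delta_g-\delta_e)$ is a combination of
weight at most $8$. The same holds for $(\delta_g-\delta_e)*\nu_n$. By
telescoping, if $g$ is a product of $L$ elements of $\Sigma_n$, both functions
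are combinations of at most $8L|\Sigma_n|^3$ atoms of level $n$, of weight at
most $8L$.

By Lemma \ref{l_group} (i), the inclusion $\Sigma_n\subseteq\Sigma_{n+1}$ and the
identity
$$\nu_n-\nu_{n+1}=\nu_n*(\delta_e-\nu_{n+1})+(\nu_n-\delta_e)*\nu_{n+1},$$
the difference $\nu_n-\nu_{n+1}$ is a combination of weight at most $C$. Now put
$g=g_{j^5}$, $g'=g_{(j+1)^5}$, $n=n(j)$ and $n'=n(j+1)$. Then $\mu_j-\mu_{j+1}$
is the convolution with $m_{W_j}$ of
$$\delta_g*(\nu_n-\nu_{n'})+(\delta_g-\delta_{g'})*\nu_{n'}
+\tfrac12\,\delta_{g'}*\nu_{n'}*(\delta_e-\delta_{z_{j+1}}).$$
We telescope the middle term along the sequence $(g_k)$. The three terms then
have weights at most $C$, $Cj^4$ and $Cj^2$.

Since $4^{n'}\leq C\log^2j$, the number of atoms and the sizes of their carriers
are at most $e^{C\log^2j}$. The elements of $\Sigma_{n'}$, and of the groups in
Lemma \ref{l_group} (iii), have length bounded by a power of $\log j$. Thus each
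carrier lies within distance $Cj^2$ of some $g_k$ with $j^5\leq k\leq(j+1)^5$.
Finally, the elements of $W_j$ have length at most $Cj^3$.
\end{proof}

\subsection{The counterexample}

For $T\in C_r^*(G)$, let $T(g)=\langle T,\chi_{\{g\}}\rangle$ be its Fourier
coefficient at $g$. The operator $T$ is supported by $E$ precisely when $T(g)=0$
for all $g\notin E$.

\begin{theorem}\label{th_discrete}
For the finitely generated group $G$ defined above, there exist $T\in C_r^*(G)$
and $u\in A(G)$ such that
$$T(g)u(g)=0\ \text{ for all }g\in G,\qquad\langle T,u\rangle\neq0.$$
Hence the set $\{g:T(g)\neq0\}$ fails reduced spectral synthesis, and
$u\notin\overline{uA(G)}$.
\end{theorem}

\begin{proof}
Let $a_j=\lceil\log^3j\rceil$ and $\sigma_j=2^{-6a_j}$. For large $j$,
$\sigma_{j+1}\leq\sigma_j\leq64\sigma_{j+1}$ and
$e^{C\log^2j}=\sigma_j^{-o(1)}$. Fix a large integer $k$; all constants and
$o(1)$ terms below are independent of it.

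\smallskip
\noindent{\it Step 1: normalisation.}
Redefine $\mu_k$ to be $0$. Then (\ref{eq_flow}) holds for $j=k$ too, if we take
for the $x_l$ negatives of point masses, for the $Q_l$ the corresponding
singletons, and positive $w_l$ of sum $1$. The bounds on $\sum|Q_l|$ and on
$\Omega_k$ remain valid. So $\Omega_i\cap\Omega_j=\emptyset$ when $i,j\geq k$ and
$|i-j|\geq2$. The measures $\mu_j$ escape to infinity, and hence
\begin{equation}\label{eq_tel}
\sum_{j\geq k}(\mu_j-\mu_{j+1})=0\quad\text{pointwise on }G.
\end{equation}
We regard the index sets $\Lambda_j$ as disjoint. For $l\in\Lambda_j$, let $c_l$
be the least multiple of $\sigma_j$ exceeding $j^{-6}|w_l|$ if $j>k$, and
exceeding $w_l$ if $j=k$. Put $y_l=w_lx_l/c_l$. With $\epsilon_k=1$ and
$\epsilon_j=j^{-2}$ for $j>k$, we have
$$\|y_l\|_\lambda\leq\epsilon_j\quad(l\in\Lambda_j),\qquad
\sum_{l\in\Lambda_j}c_l\leq C\epsilon_j.$$

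\smallskip
\noindent{\it Step 2: modulation along the centre.}
Let $\bb K_j$ be the field with $1/\sigma_j$ elements, and ${\rm Tr}$ its trace
onto $\bb F_2$. Choose distinct non-zero $\alpha_l\in\bb K_j$ for
$l\in\Lambda_j$, and let
$$b_l(x,y,z)=(-1)^{{\rm Tr}(\alpha_l(xy+z))},\qquad(x,y,z)\in\bb K_j^3.$$
Identify $\bb K_j^3$ with the group generated by the first $18a_j$ elements $z_i$
with $i\equiv0\pmod3$ if $j$ is even, and with $i\equiv1\pmod3$ if $j$ is odd. We
view $b_l$ as a function on $Z$ that depends only on these coordinates. For
$l\in\Lambda_j\cup\Lambda_{j+1}$, the coordinates involved all have index less
than $j$. Direct computation gives the following two properties.
\begin{itemize}
\item[(B1)] For $l\in\Lambda_j$, the function $b_l$ has exactly $\sigma_j^{-2}$
non-zero Fourier coefficients, each of modulus $\sigma_j$. The spectra of these
functions are pairwise disjoint.
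\item[(B2)] For distinct $l,l'\in\Lambda_j\cup\Lambda_{j+1}$, the product of a
translate of $b_l$ and a translate of $b_{l'}$ has mean zero and $\PM$-norm at
most $\sigma_j$.
\end{itemize}
Indeed, if $l,l'$ lie in the same index set, the product in (B2) is, up to sign,
a character in $(x,y)$ times the function defined by $\alpha_l+\alpha_{l'}\neq0$.
If they do not, the two factors depend on disjoint coordinates.

For $l\in\Lambda_j$, the multiplication map $Q_l\times W_j\to G$ is injective.
Define functions supported on its image by
$$t_l(gw)=\frac{y_l(g)b_l(w)}{\sigma_j|W_j|},\qquad
v_l(gw)=c_l\sigma_jb_l(w),\qquad g\in Q_l,\ w\in W_j.$$
Since $b_l^2=1$,
\begin{equation}\label{eq_diag}
\sum_{l\in\Lambda_j}t_lv_l=\mu_j-\mu_{j+1}.
\end{equation}
By (B1), $\lambda(t_l)$ is the product of $\lambda(y_l)$ and a central partial
isometry, and these partial isometries have orthogonal supports as $l$ runs
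through $\Lambda_j$. Hence $\|\sum_{l\in\Lambda_j}t_l\|_\lambda\leq\epsilon_j$.
The set $Q_lW_j$ is a coset of a direct product $H\times W_j$, so (B1) also gives
$\|v_l\|_{A(G)}=c_l$. Therefore
$$T_0=\sum_{j\geq k}\lambda\Big(\sum_{l\in\Lambda_j}t_l\Big)\in C_r^*(G),\qquad
u_0=\sum_{j\geq k}\sum_{l\in\Lambda_j}v_l\in A(G),$$
and both have norm at most $C$. For $l\neq l'$ we have
$\langle\lambda(t_l),v_{l'}\rangle=0$, either because the supports are disjoint
or by (B2). The series over $j$ converge absolutely in norm, so (\ref{eq_diag})
gives
\begin{equation}\label{eq_pair}
\langle T_0,u_0\rangle=\sum_{j\geq k}\big(\mu_j(G)-\mu_{j+1}(G)\big)=-1.
\end{equation}

\smallskip
\noindent{\it Step 3: separation.}
Put $\Omega_{k-1}=\emptyset$. The sets $\Omega_j\setminus\Omega_{j-1}$,
$j\geq k$, are disjoint, and $u_0$ and the coefficients of $T_0$ vanish off their
union. The set $\Omega_j\setminus\Omega_{j-1}$ is a union of at most
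$\sigma_j^{-o(1)}$ cosets of $W=W_{j-1}$. Fix such a coset and identify it with
$W$ by a translation. Let $t$ and $v$ be the restrictions to it of
$g\mapsto T_0(g)$ and $u_0$, and put $a=a_{j+1}$ and $\sigma=\sigma_{j+1}$.

Only the indices $l\in\Lambda_j\cup\Lambda_{j+1}$ contribute on this coset, and
there are at most $\sigma^{-o(1)}$ of them. For each of them, $t_l$ and $v_l$
restrict to multiples of a translate of $b_l$. The first coefficient has modulus
at most $1/(\sigma|W|)$. The second lies in $\sigma^2\bb Z$ and has modulus at
most $C\sigma$. It follows that
$$\|t\|_\lambda\leq\sigma^{-o(1)},\qquad\|tv^2\|_1\leq\sigma^{1-o(1)}.$$
In the expansion of $tv$, the terms $t_lv_l$ add up to zero, by (\ref{eq_diag})
and (\ref{eq_tel}). By (B2), each of the other terms has $\lambda$-norm at most
$C\sigma$. Hence $\|tv\|_\lambda\leq\sigma^{1-o(1)}$.

Neither $t$ nor $v$ depends on the coordinates $z_i$ with $i\equiv2\pmod3$, and
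$W$ has more than $800a^3$ of these. Lemma \ref{l_sep} therefore yields
$\tilde t$ and $\tilde v$ with $\tilde t\tilde v=0$ and
$$\|\tilde t-t\|_\lambda+\|\tilde v-v\|_{A(W)}\leq\sigma^{1/6-o(1)}.$$
Replace $t,v$ by $\tilde t,\tilde v$ on every such coset. The corrections are
finitely supported, and their norms add up to at most
$\sum_{j\geq k}\sigma_j^{1/6-o(1)}$, which tends to $0$ as $k\to\infty$. We
obtain $T\in C_r^*(G)$ and $u\in A(G)$ with $T(g)u(g)=0$ for all $g$. If $k$ is
large enough, then $\langle T,u\rangle\neq0$ by (\ref{eq_pair}).

Finally, $\langle T,uv\rangle=0$ for all finitely supported $v$, and hence, by
density, for all $v\in A(G)$. Thus $u\notin\overline{uA(G)}$.
\end{proof}

\begin{corollary}
There is a finitely generated discrete group $G$ such that $A(G)$ fails Ditkin's
condition at infinity and has no approximate identity, bounded or not. Some
subset of $G$ satisfies local spectral synthesis but not spectral synthesis.
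\end{corollary}

\begin{proof}
An approximate identity would give $u\in\overline{uA(G)}$. In a discrete group,
a finitely supported function that vanishes on $E$ belongs to $J(E)$, so every
set satisfies local spectral synthesis.
\end{proof}

\section{Connection with compact operator synthesis}\label{s_c}

For a closed subset $E$ of a second countable locally compact group $G$, let
$E^*=\{(s,t):ts^{-1}\in E\}$. By \cite[Theorem 5.1]{stt}, $E^*$ satisfies compact
operator synthesis exactly when $E$ satisfies reduced local spectral synthesis.
By \cite{lt}, $E^*$ satisfies operator synthesis exactly when $E$ satisfies local
spectral synthesis. We refer to these papers for the definitions.

\begin{corollary}
For a locally compact group $G$, the following are equivalent:
\begin{itemize}
\item[(i)] $G$ is discrete;
\item[(ii)] every closed subset of $G$ satisfies reduced local spectral
synthesis;
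\item[(iii)] every compact subset of $G$ satisfies reduced spectral synthesis.
\end{itemize}
If $G$ is second countable, they are also equivalent to:
\begin{itemize}
\item[(iv)] $E^*$ satisfies compact operator synthesis for every closed set
$E\subseteq G$.
\end{itemize}
\end{corollary}

\begin{proof}
The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) are immediate, and
(iii)$\Rightarrow$(i) follows from Theorem \ref{th_main}. The equivalence of (ii)
and (iv) is the transference theorem just quoted.
\end{proof}

The next statement shows that neither transference theorem holds with the word
``local'' omitted.

\begin{corollary}
There are a countable discrete group $G$ and a set $E\subseteq G$ such that $E^*$
satisfies operator synthesis, and hence compact operator synthesis, while $E$
fails reduced spectral synthesis, and hence spectral synthesis.
\end{corollary}

\begin{proof}
The set in Theorem \ref{th_discrete} satisfies local spectral synthesis, because
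the group is discrete.
\end{proof}

\begin{remark}\rm
(i) By \cite[Theorem 3.16]{stt}, a non-discrete second countable group with a set
that fails reduced spectral synthesis has such a set that is the closure of its
interior. By Theorem \ref{th_main}, this conclusion holds for every non-discrete
second countable locally compact group.

(ii) Theorem \ref{th_discrete} does not determine which discrete groups have a
set that fails reduced spectral synthesis. Its proof uses an infinite centre,
and leaves the case of ${\rm SL}_3(\bb Z)$ open.
\end{remark}

\end{document}
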